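\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\girth}{{\rm girth}}
\newcommand{\length}{{\rm length}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\av}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{conjecture}{Sch\"affer's conjecture}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Isosystolic Averaging and the Girth of Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Averaging over the great circles of a Euclidean sphere is combined with the
Cayley transform of a norm to prove Sch\"affer's girth conjecture in every
dimension, finite or infinite, that is at least $10^7$: the girth is at most
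$2\pi$, with equality only for inner product spaces.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

By a classical theorem of Go\l\k{a}b \cite{Golab}, the unit circle of a normed
plane, measured in its own norm, has length between $6$ and $8$. In
\cite{Schaffer:1}, J.~J.~Sch\"affer extended this invariant to every real normed
space $X$ of dimension at least two. The {\it girth\/} of $X$ is the infimum of
the lengths of the centrally symmetric closed curves on its unit sphere. It is
twice the systole of the projective space of $X$, and it equals $2\pi$ for inner
product spaces. Sch\"affer made two conjectures about it (see \cite{Schaffer:2}
and the introduction of \cite{Alvarez:girth}). The first, that a space and its
dual have the same girth, was proved by \'Alvarez Paiva \cite{Alvarez:girth}.
The second is the following.

\begin{conjecture}
If $\dim X \geq 3$, then $\girth(X) \leq 2\pi$, and equality holds only if $X$
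is an inner product space.
\end{conjecture}

The girth of a space does not exceed that of its subspaces. As Sch\"affer
observed, Dvoretzky's theorem therefore gives the bound $2\pi + o(1)$ as the
dimension grows, and the bound $2\pi$ in infinite dimensions. Bernig
\cite{Bernig} proved the sharp bound $2\pi$ for the {\it quotient girth\/} of
Faifman \cite{Faifman}, but that invariant bounds the girth from below. To our
knowledge, the conjectured inequality had not been established in any finite
dimension, nor the case of equality in infinite dimensions.

This paper proves both in all but finitely many dimensions.

\begin{theorem}\label{main:1}
If $X$ is a real normed space whose dimension, finite or infinite, is at least
$10^7$, then
$$
\girth(X) \leq 2\pi \ .
$$
Equality holds if and only if the norm comes from an inner product.
\end{theorem}

The method comes from \'Alvarez Paiva's work \cite{Alvarez:dual} on isosystolic
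inequalities, which develops ideas of Loewner, Pu \cite{Pu}, and Berger. There,
a systole is bounded by the mean length of the closed geodesics of a symmetric
model, and this mean is identified with a dual mixed volume. When the metric
is not suitably related to the model, a canonical transformation is applied
before averaging. Normal forms of this kind later gave the local systolic
inequalities of \cite{Alvarez-Balacheff} and \cite{Abbondandolo-Benedetti}.
Those results need a smooth metric close to the model, and the unit sphere of a
normed space need be neither smooth nor nearly round.

In the first part of the paper, the canonical transformation is replaced by a
linear change of coordinates in phase space that is available for every norm.
It is the parameterization of monotone operators due to Minty \cite{Minty} and
Moreau \cite{Moreau}. Given a Euclidean norm $|\cdot|$, it encodes the norm of
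$X$ in a $1$-Lipschitz map $T$, its {\it Cayley transform,} which satisfies
$$
\|\omega + T\omega\|^2 = |\omega|^2 - |T\omega|^2 .
$$
The Euclidean norm can be chosen so that $T$ has no linear part. We then say
that $T$ is {\it balanced,} and call the mean $D$ of $|T|^2$ over the Euclidean
unit sphere the {\it defect.} It vanishes only when the two norms coincide. The
number $1-D$ is the mean of $\rho^{-2}$, where $\rho$ is the radial function of
the star body $\|\omega + T\omega\| \leq 1$. It is thus a dual mixed volume in
the sense of Lutwak \cite{Lutwak}.

In the second part, $T$ is used to turn each great circle into a symmetric
closed curve that leaves the plane of the circle. The components of $T$ normal
to the plane shorten the curve, while those in the plane may lengthen it. There
are $n-2$ of the former and only two of the latter, and averaging over all
great circles gives the following estimate.

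\begin{theorem}\label{main:2}
Let $X = (\R^n,\|\cdot\|)$ with $n \geq 10^7$. If the Cayley transform of
$\|\cdot\|$ is balanced and has defect $D$, then
$$
\girth(X)^2 \leq 4\pi^2 \left(1 - \frac{D}{20}\right) .
$$
\end{theorem}

The constants have been chosen to make the estimates easy to check, and $10^7$
has no geometric meaning. The dimensions $3 \leq n < 10^7$ are out of the reach
of these estimates, and nothing is claimed about them.

\section{Symmetric loops}

In this section we fix some notation and recall that test curves for the girth
need only stay outside the unit ball.

\begin{definition}
A function $f$ on $\R$ with values in a vector space is {\it antiperiodic\/} if
$f(t+\pi) = -f(t)$. A {\it symmetric loop\/} in a finite-dimensional normed
space is an antiperiodic Lipschitz curve $q$. Its length is
$\int_0^{2\pi} \|q'(t)\| \, dt$.
\end{definition}

The girth is the infimum of the lengths of the symmetric loops on the unit
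sphere. The next fact goes back to Sch\"affer \cite{Schaffer:1,Schaffer:2}. We
include a proof.

\begin{proposition}\label{outside}
Every symmetric loop $q$ in a finite-dimensional normed space $X$ satisfies
$$
\girth(X) \, \min_t \|q(t)\| \leq \length(q) \ .
$$
\end{proposition}

\proof
Consider the symmetric loops contained in $\{\|\cdot\| \geq 1\}$. A symmetric
loop of length $L$ lies in the ball of radius $L/4$. By the Arzel\`a--Ascoli
theorem and the lower semicontinuity of length, there are shortest loops in
this class, and among them there is one, $q$, of least length for an auxiliary
Euclidean norm. Parameterize it with constant speed. It is enough to show that
$q$ lies on the unit sphere.

If $\|q(t)\| > 1$, we may replace a short arc about $q(t)$, and the opposite
arc, by their chords. This does not increase the length, and it decreases the
Euclidean length unless the arc is straight. Hence $q$ is affine on each
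component of the set $\{t : \|q(t)\| > 1\}$. Since $q$ is closed and not
constant, such a component is a bounded interval. Its image is a segment with
both ends on the unit sphere, and so lies in the unit ball. This is a
contradiction.
\qed

\medskip
From now on $\R^n$ carries its standard inner product, with Euclidean norm
$|\cdot|$. For a $2\pi$-periodic function $f$ we write
$$
\av{f} := \frac{1}{2\pi}\int_0^{2\pi} f(t) \, dt
\quad \mbox{and} \quad
|f|_2 := \left(\av{|f|^2}\right)^{1/2} .
$$
A bounded measurable antiperiodic function $f$ has exactly one antiperiodic
primitive,
$$
\I f(t) := \frac{1}{2}\int_{t-\pi}^{t} f(r) \, dr \ ,
$$
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{primitive}
\sup |\I f| \leq \frac{\pi}{2} \, |f|_2 \ .
\end{equation}

\section{The Cayley transform of a norm}

The graph of the Legendre transform of a norm is a Lagrangian cone in
$\R^n \times \R^n$, which may be quite singular. Seen from the diagonal, it is
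always the graph of a $1$-Lipschitz map.

\begin{definition}
Let $\|\cdot\|$ be a norm on $\R^n$. For $\omega \in \R^n$, let $V(\omega)$ be
the unique point at which the function
$$
v \longmapsto \|v\|^2 + |v - 2\omega|^2
$$
attains its minimum. The {\it Cayley transform\/} of the norm is the map
$T\omega := V(\omega) - \omega$.
\end{definition}

The following properties are standard in convex analysis
(\cite{Minty,Moreau}).

\begin{proposition}\label{cayley}
The map $T$ is odd and positively homogeneous of degree one. Moreover:
\begin{itemize}
\item[(a)] $\|\omega + T\omega\|^2 = |\omega|^2 - |T\omega|^2$;
\item[(b)] $\|q\|^2 \geq 2\ip{\omega - T\omega}{q} - |\omega|^2 + |T\omega|^2$
           for all $q$ and $\omega$;
\item[(c)] $|T\omega - T\omega'| \leq |\omega - \omega'|$;
\item[(d)] $T$ is the gradient of an even $C^1$ function $\Theta$ that is
           homogeneous of degree two.
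\end{itemize}
In particular, if $T = 0$, then $\|\cdot\| = |\cdot|$.
\end{proposition}

\proof
Write $V = \omega + T\omega$ and $P = \omega - T\omega$. The minimality of $V$
says that $P = 2\omega - V$ is a subgradient of $\frac12\|\cdot\|^2$ at $V$:
$$
\|q\|^2 \geq \|V\|^2 + 2\ip{P}{q - V} \quad \mbox{for all } q \ .
$$
Taking $q = tV$ with $t$ close to $1$ gives $\ip{P}{V} = \|V\|^2$. This is (a),
and (b) follows. Subgradients of a convex function are monotone, so
$$
0 \leq \ip{P - P'}{V - V'} = |\omega - \omega'|^2 - |T\omega - T\omega'|^2 ,
$$
which is (c). Finally, the minimum value $m(\omega)$ in the definition of $V$ is
a Moreau envelope. It is therefore of class $C^1$, with gradient
$4(2\omega - V(\omega))$. The function
$\Theta := \frac12 |\omega|^2 - \frac14 m(\omega)$ satisfies (d).
\qed

\medskip
Let $\sigma$ be the invariant probability measure on $S^{n-1}$.

\begin{definition}
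The Cayley transform $T$ is {\it balanced\/} if
$\int T\omega \otimes \omega \ d\sigma(\omega) = 0$. Its {\it defect\/} is
$$
D := \int_{S^{n-1}} |T\omega|^2 \, d\sigma(\omega) \ .
$$
\end{definition}

\begin{proposition}\label{balanced}
Every $n$-dimensional normed space is isometric to $\R^n$ with a norm whose
Cayley transform is balanced.
\end{proposition}

\proof
Start with any norm on $\R^n$, and choose $C$ so that
$|v|/C \leq \|v\| \leq C|v|$. For a symmetric matrix $H$, let $T_H$ be the
Cayley transform of the norm $\|v\|_H := \|e^H v\|$, and set
$$
M(H) := \int T_H\omega \otimes \omega \ d\sigma(\omega) \ .
$$
This matrix depends continuously on $H$. It is symmetric, because $T_H$ is a
gradient and the derivative of a function along a rotation field has mean zero.

We work in an orthonormal basis $e_i$ with $He_i = h_i e_i$. Let $|\omega| = 1$,
$V = \omega + T_H\omega$, and $P = \omega - T_H\omega$. By
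proposition~\ref{cayley}(a) we have $\|V\|_H \leq 1$, and hence
$|V_i| \leq Ce^{-h_i}$. Part (b), with $q = \pm e_i/\|e_i\|_H$, gives
$|P_i| \leq \|e_i\|_H \leq Ce^{h_i}$. Now
$$
M(H)_{ii} = -\frac1n + \int V_i \, \omega_i \, d\sigma
          = \frac1n - \int P_i \, \omega_i \, d\sigma \ .
$$
Using the first expression when $h_i \geq 0$ and the second when $h_i < 0$, we
obtain
$$
h_i M(H)_{ii} \leq -\frac{|h_i|}{n} + C|h_i|e^{-|h_i|}
\leq -\frac{|h_i|}{n} + C \ .
$$
Thus ${\rm tr}(H M(H)) < 0$ on the boundary of a large ball in the space of
symmetric matrices. By Brouwer's theorem, $M$ vanishes at some point of this
ball.
\qed

\section{Lifting a great circle}

In this section we prove an inequality for each individual plane. It holds in
every dimension, and $T$ need not be balanced.

Let $(x,y)$ be an orthonormal pair spanning a plane $E$, and put
$$
x(t) := \cos t \, x + \sin t \, y \ , \qquad y(t) := x'(t) = x(t + \pi/2) \ .
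$$
For $\omega \in E$, split $T\omega = S\omega + \tau\omega$ with $S\omega \in E$
and $\tau\omega \in E^{\perp}$. Both $S$ and $\tau$ are odd, homogeneous, and
$1$-Lipschitz, and $S$ is the gradient of the restriction of $\Theta$ to $E$.
Let $\varphi_0$ be the antiperiodic primitive of $t \mapsto \tau y(t)$, and set
$$
m_0 := |\varphi_0|_2^2 \ , \qquad m_1 := |\varphi_0'|_2^2 \ , \qquad
\mu := \tfrac12\left(|\varphi_0|^2 - m_0\right) .
$$
The function $\mu$ is $\pi$-periodic and has mean zero. The errors will be
measured by
$$
s := |Sx(\cdot)|_2 \ , \qquad p := |\mu'|_2 \ , \qquad \varepsilon := s + p \ .
$$

\begin{theorem}\label{one-plane}
If $\lambda := \girth(\R^n,\|\cdot\|)/2\pi$, then for every orthonormal pair
$(x,y)$
$$
m_1 - m_0 \leq (1 - \lambda^2)_+ + 105 \, \varepsilon\sqrt{m_1}
+ 5625 \, \varepsilon^2 .
$$
\end{theorem}

The idea is best seen when $\varepsilon = 0$. The symmetric loop
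$x(t) + \varphi_0(t)$ then has velocity $y(t) + Ty(t)$, whose squared norm has
mean $1 - m_1$. The squared norm of the loop itself never falls below
$1 - m_0$. Hence $\lambda^2(1 - m_0) \leq 1 - m_1$. In general the circle $x(t)$
must be adjusted, and the cost of doing so has to be bounded without any
smoothness of the norm. We prepare for this with three lemmas.

Define a norm $N$ on $E$ by
\begin{equation}\label{N}
N(v)^2 := \min_{w \in E^{\perp}} \left(\|v + w\|^2 + |w|^2\right) .
\end{equation}

\begin{lemma}\label{plane-norm}
For $\omega \in E$, the vector $\omega - S\omega$ is a subgradient of
$\frac12 N^2$ at $\omega + S\omega$, and
\begin{equation}\label{N-identity}
N(\omega + S\omega)^2 = |\omega|^2 - |S\omega|^2
= |\omega + S\omega|^2 - 4\Theta(\omega) - 2|S\omega|^2 .
\end{equation}
\end{lemma}

\proof
For $v \in E$ and $w \in E^{\perp}$, proposition~\ref{cayley}(b) reads
$$
\|v + w\|^2 + |w|^2 \geq 2\ip{\omega - S\omega}{v} - |\omega|^2 + |S\omega|^2
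+ |w - \tau\omega|^2 .
$$
By part (a), equality holds for $v = \omega + S\omega$ and $w = \tau\omega$.
This gives the subgradient and the first identity. The second follows from
Euler's relation $\ip{\omega}{S\omega} = 2\Theta(\omega)$.
\qed

\medskip
The map $\omega \mapsto \omega + S\omega$ need not have a continuous inverse.
It does preserve the circular order of directions, and this is enough for an
estimate in the mean.

\begin{lemma}\label{inverse}
Assume that $|S\omega| \leq |\omega|/10$ on $E$. Let $v$ be a bounded measurable
antiperiodic function such that $v(t)$ is a positive multiple of
$x(t + \gamma(t))$, where $\gamma$ is bounded, measurable, and $\pi$-periodic.
There is a bounded measurable antiperiodic solution $\omega(t) \in E$ of
$\omega + S\omega = v$ such that $\omega(t)$ is a positive multiple of
$x(t + \theta(t))$, with
$$
|\theta|_2 \leq 2\left(|\gamma|_2^2 + (1.01 \, s)^2\right)^{1/2} ,
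\qquad \mbox{and} \quad |\theta|_2 \leq 1.01 \, s \quad \mbox{if } \gamma = 0 \ .
$$
Moreover, the function $r := |S\omega|/|\omega|$ satisfies
\begin{equation}\label{r}
|r|_2 \leq s + |\theta|_2 \quad \mbox{and} \quad
|\omega(t) - x(t)| \leq \tfrac{10}{9}\left(|v(t) - x(t)| + r(t)\right) .
\end{equation}
\end{lemma}

\proof
The vector $x(t) + Sx(t)$ is a positive multiple of $x(\Psi(t))$, where
$\Psi(t) = t + \alpha(t)$ and $\alpha$ is Lipschitz and $\pi$-periodic, with
$$
|\alpha(t)| \leq \arcsin |Sx(t)| \leq 1.01 \, |Sx(t)| \ .
$$
For almost every $t$ the homogeneous map $S$ is differentiable at $x(t)$, and
$$
\Psi'(t) = \frac{\det(I + dS)}{|x(t) + Sx(t)|^2} \geq 0 \ ,
$$
because $dS$ has operator norm at most one. Thus $\Psi$ is nondecreasing and
onto. Let $t + \theta(t)$ be the least solution of
$\Psi(t + \theta(t)) = t + \gamma(t)$, and let $\omega(t)$ be the positive
multiple of $x(t + \theta(t))$ for which $\omega + S\omega = v$.

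Fix $\ell > 0$. By the monotonicity of $\Psi$,
\begin{eqnarray*}
\theta(t) > \ell & \Longrightarrow & \gamma(t) - \alpha(t + \ell) \geq \ell \ , \\
\theta(t) < -\ell & \Longrightarrow & \gamma(t) - \alpha(t - \ell) \leq -\ell \ .
\end{eqnarray*}
Since Lebesgue measure on the circle is invariant under translations,
$$
{\rm meas}\{|\theta| > \ell\} \leq {\rm meas}\{|\gamma| \geq \ell/2\}
+ {\rm meas}\{|\alpha| \geq \ell/2\} \ .
$$
When $\gamma = 0$, the right side can be replaced by
${\rm meas}\{|\alpha| \geq \ell\}$. Multiplying by $2\ell$ and integrating in
$\ell$ gives both bounds on $|\theta|_2$.

The first inequality in (\ref{r}) holds because
$r(t) = |Sx(t + \theta(t))| \leq |Sx(t)| + |\theta(t)|$. For the second, note
that
$$
|\omega - x| \leq |v - x| + r|\omega| \leq |v - x| + r + \tfrac{1}{10}|\omega - x| \ .
$$
\qed

\medskip
The adjusted circle is $R(t)x(t)$, where $R > 0$ is chosen so that
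\begin{equation}\label{R}
N(R(t)x(t))^2 = 1 + 2\mu(t) \ .
\end{equation}

\begin{lemma}\label{adjusted}
If $\varepsilon \leq 1/75$, then (\ref{R}) defines a $\pi$-periodic Lipschitz
function $R$, and there are bounded measurable antiperiodic functions $\zeta$
and $\eta$ with values in $E$ such that
$$
\zeta + S\zeta = Rx \ , \qquad \eta + S\eta = (Rx)' \ ,
$$
and
$$
|R'|_2 \leq 3\varepsilon \ , \qquad |\zeta - x|_2 \leq 6\varepsilon \ , \qquad
|\eta - y|_2 \leq 15\varepsilon \ .
$$
\end{lemma}

\proof
The function $|Sx(t)|$ is $1$-Lipschitz and $\pi$-periodic. If it exceeded
$1/10$ somewhere, we would have
$$
s^2 \geq \frac{2}{\pi}\int_0^{1/10} u^2 \, du = \frac{2}{3000\pi} > \frac{1}{75^2} \ .
$$
Hence lemma~\ref{inverse} applies. Since $\mu$ is $\pi$-periodic and vanishes
somewhere,
$$
|\mu| \leq \frac12\int_0^{\pi} |\mu'| \, dt \leq 2p \leq 0.03 \ .
$$
In particular, $R$ is well defined and Lipschitz.

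Apply lemma~\ref{inverse} to $v = x(\cdot)$, and call the resulting functions
$\omega_1$, $\theta_1$, and $r_1$. We have $|\theta_1|_2 \leq 1.01 \, s$,
$|r_1|_2 \leq 2.01 \, s$, and $r_1 \leq 1/10$. Write $\nu(t) := N(x(t))$. By
(\ref{N-identity}), $\nu^2 = |\omega_1|^2(1 - r_1^2)$. Since also
$(1 - r_1)|\omega_1| \leq 1 \leq (1 + r_1)|\omega_1|$,
$$
\frac{1 - r_1}{1 + r_1} \leq \nu^2 \leq \frac{1 + r_1}{1 - r_1} \ .
$$
From $R^2 = (1 + 2\mu)/\nu^2$ we obtain $R \leq 1.14$ and
$|\log R| \leq 1.04 \, |\mu| + 1.01 \, r_1$. Therefore
$|R - 1| \leq 1.14 \, |\log R| \leq 1.2(|\mu| + r_1)$, and
\begin{equation}\label{R-1}
|R - 1|_2 \leq 1.2(2p + 2.01 \, s) \leq 3\varepsilon \ .
\end{equation}

At a point where $\nu$ is differentiable, the subgradient of
lemma~\ref{plane-norm} gives
$$
\nu\nu' = \ip{\omega_1 - S\omega_1}{y} = \ip{2\omega_1 - x}{y}
= 2|\omega_1|\sin\theta_1 \ .
$$
It follows that
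$$
\left|\frac{\nu'}{\nu}\right| = \frac{2|\sin\theta_1|}{|\omega_1|(1 - r_1^2)}
\leq \frac{2|\theta_1|}{1 - r_1} \leq \frac{20}{9}\,|\theta_1| \ .
$$
As $R'/R = \mu'/(1 + 2\mu) - \nu'/\nu$, we conclude that
\begin{equation}\label{R'}
|R'/R|_2 \leq \frac{p}{0.94} + \frac{20}{9} \cdot 1.01 \, s \leq 2.3 \, \varepsilon
\quad \mbox{and} \quad |R'|_2 \leq 3\varepsilon \ .
\end{equation}

The solution that lemma~\ref{inverse} assigns to $v = Rx$ is
$\zeta := R\omega_1$. By (\ref{r}) and (\ref{R-1}),
$$
|\zeta - x|_2 \leq \tfrac{10}{9}(3 + 2.01)\varepsilon \leq 6\varepsilon \ .
$$

Finally, $(Rx)' = R'x + Ry$ is a positive multiple of $y(t + \gamma(t))$ with
$\gamma = -\arctan(R'/R)$. Apply lemma~\ref{inverse} to this function, with the
circle $y(\cdot)$ in place of $x(\cdot)$, and call the results $\eta$,
$\theta_2$, and $r_2$. By (\ref{R'}),
$$
|\theta_2|_2 \leq 2\left(2.3^2 + 1.01^2\right)^{1/2}\varepsilon \leq 6\varepsilon
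\quad \mbox{and} \quad |r_2|_2 \leq 7\varepsilon \ .
$$
Since $|(Rx)' - y|_2 \leq |R'|_2 + |R - 1|_2 \leq 6\varepsilon$, inequality
(\ref{r}) yields
$|\eta - y|_2 \leq \frac{10}{9} \cdot 13\varepsilon \leq 15\varepsilon$.
\qed

\medskip
\noindent
{\it Proof of theorem~\ref{one-plane}.\ }
If $\varepsilon > 1/75$, then $m_1 - m_0 \leq 1 < 5625 \, \varepsilon^2$. We may
therefore assume that $\varepsilon \leq 1/75$. With the notation of
lemma~\ref{adjusted}, consider the symmetric loop
$$
q := Rx + \varphi \ , \qquad \mbox{where} \quad \varphi := \I(\tau\eta) \ .
$$

We first bound its distance to the origin. By (\ref{primitive}),
$$
|\varphi_0| \leq \frac{\pi}{2}\sqrt{m_1} \quad \mbox{and} \quad
|\varphi - \varphi_0| \leq \frac{\pi}{2}\,|\eta - y|_2 \leq \frac{15\pi}{2}\,\varepsilon \ .
$$
The definitions (\ref{N}) and (\ref{R}) then give, for every $t$,
\begin{eqnarray*}
\|q\|^2 & \geq & N(Rx)^2 - |\varphi|^2 \ = \ 1 - m_0 + |\varphi_0|^2 - |\varphi|^2 \\
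& \geq & 1 - m_0 - 75\,\varepsilon\sqrt{m_1} - 556\,\varepsilon^2 \ =: \ A \ .
\end{eqnarray*}

We now bound its speed. By construction $q' = \eta + S\eta + \tau\eta =
\eta + T\eta$ almost everywhere. Proposition~\ref{cayley}(a) and
(\ref{N-identity}) show that
$$
\|q'\|^2 = |\eta|^2 - |S\eta|^2 - |\tau\eta|^2
\leq R^2 + R'^2 - 4\Theta(\eta) - |\tau\eta|^2 .
$$
Applied to $\zeta$, the same identity gives
$R^2 = 1 + 2\mu + 4\Theta(\zeta) + 2|S\zeta|^2$. Since $\av{\mu} = 0$,
\begin{equation}\label{speed}
\av{\|q'\|^2} \leq 1 - |\tau\eta|_2^2 + |R'|_2^2 + 2|S\zeta|_2^2
+ 4\left(\av{\Theta(\zeta)} - \av{\Theta(\eta)}\right) .
\end{equation}
The last term is of second order, because the curves $x(\cdot)$ and $y(\cdot)$
trace the same circle and so $\av{\Theta(x)} = \av{\Theta(y)}$. Indeed, as the
gradient $S$ of $\Theta$ on $E$ is $1$-Lipschitz,
\begin{eqnarray*}
\left|\av{\Theta(\zeta)} - \av{\Theta(x)}\right| & \leq &
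s\,|\zeta - x|_2 + \tfrac12|\zeta - x|_2^2 \ \leq \ 24\,\varepsilon^2 , \\
\left|\av{\Theta(\eta)} - \av{\Theta(y)}\right| & \leq &
s\,|\eta - y|_2 + \tfrac12|\eta - y|_2^2 \ \leq \ 127.5\,\varepsilon^2 .
\end{eqnarray*}
For the other terms we have $|R'|_2 \leq 3\varepsilon$,
$|S\zeta|_2 \leq s + |\zeta - x|_2 \leq 7\varepsilon$, and
$$
|\tau\eta|_2^2 \geq m_1 - 2\sqrt{m_1}\,|\eta - y|_2
\geq m_1 - 30\,\varepsilon\sqrt{m_1} \ .
$$
Substituting in (\ref{speed}), we find
$$
\av{\|q'\|^2} \leq 1 - m_1 + 30\,\varepsilon\sqrt{m_1} + 713\,\varepsilon^2 \ =: \ B \ .
$$

By proposition~\ref{outside} and the Cauchy--Schwarz inequality,
$\lambda^2 \max(A,0) \leq B$. Since $A \leq 1$ and $B \geq 0$, this implies that
$A - B \leq (1 - \lambda^2)_+$. In other words,
$$
m_1 - m_0 \leq (1 - \lambda^2)_+ + 105\,\varepsilon\sqrt{m_1} + 1269\,\varepsilon^2 .
$$
\qed

\section{Averaging over the orthogonal group}

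We now let the pair $(x,y)$ vary. The symbol $\E$ denotes the mean with respect
to the $O(n)$-invariant probability measure on orthonormal pairs. For each $t$,
the pair $(x(t),y(t))$ has the same distribution as $(x,y)$. Throughout this
section $T$ is balanced, $D$ is its defect, and $n \geq 100$.

The proof of theorem~\ref{main:2} consists in showing that the left side of
theorem~\ref{one-plane} is, on average, a fixed fraction of $D$, while
$\varepsilon^2$ is of order $D/n$.

\begin{lemma}\label{average:s}
We have $\E\, s^2 \leq 2D/n$ and $\E\, m_1 = D - \E\, s^2$.
\end{lemma}

\proof
The identity follows from $|T|^2 = |S|^2 + |\tau|^2$. For the inequality, let
$\nabla$ denote the gradient on $S^{n-1}$, so that
$T\omega = 2\Theta(\omega)\omega + \nabla\Theta(\omega)$ on the sphere. If $Q$
is a quadratic form, its Euclidean gradient is linear, and the balancing
condition gives
$$
\int \left(4\Theta Q + \ip{\nabla\Theta}{\nabla Q}\right) d\sigma = 0 \ .
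$$
Taking $Q = |\omega|^2$ and then $Q$ harmonic, we see that the even function
$\Theta$ has no spherical harmonics of degree $0$ or $2$. Hence
$$
4(n+2)\int \Theta^2 \, d\sigma \leq \int |\nabla\Theta|^2 \, d\sigma \leq D \ .
$$
Given $x$, the vector $y$ is uniformly distributed on the unit sphere of
$x^{\perp}$. Therefore
$$
\E\, s^2 = 4\int \Theta^2 \, d\sigma + \frac{1}{n-1}\int |\nabla\Theta|^2 \, d\sigma
\leq \left(\frac{1}{n+2} + \frac{1}{n-1}\right) D \leq \frac{2D}{n} \ .
$$
\qed

\begin{lemma}\label{average:m}
We have $\E\, m_0 \leq 7D/9$.
\end{lemma}

\proof
Let $c_k$, for $k$ odd, be the Fourier coefficients of $t \mapsto Ty(t)$, and
put $D_k := \E(|c_k|^2 + |c_{-k}|^2)$ for $k > 0$. Then $\sum D_k = D$. Since
$\varphi_0$ is the orthogonal projection of $\I(Ty)$ to $E^{\perp}$,
\begin{equation}\label{wirtinger}
\E\, m_0 \leq \sum_k \frac{D_k}{k^2} \leq D_1 + \frac{D - D_1}{9} \ .
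\end{equation}

Expand $T = \sum T_j$ in vector-valued spherical harmonics. As $T$ is odd and
balanced, only odd degrees $j \geq 3$ occur. By the Funk--Hecke formula,
$$
\E\,\ip{Ty(t)}{Ty(0)} = \sum_j \frac{C_j(\cos t)}{C_j(1)} \int |T_j|^2 \, d\sigma \ ,
$$
where $C_j$ is the Gegenbauer polynomial of degree $j$ and index
$\kappa = (n-2)/2$. The $k$-th Fourier coefficient of the left side is
$\E|c_k|^2$. Factoring the generating function
$(1 - 2z\cos t + z^2)^{-\kappa}$ gives
$$
C_j(\cos t) = \sum_{l=0}^{j} a_l \, a_{j-l} \, e^{i(j-2l)t} \ , \qquad
a_l = \frac{\kappa(\kappa+1)\cdots(\kappa+l-1)}{l!} \ .
$$
For $j = 2l+1$ with $l \geq 1$, the ratio of the coefficient of $e^{it}$ to that
of $e^{3it}$ is
$$
\frac{a_l \, a_{l+1}}{a_{l-1} \, a_{l+2}}
= \frac{\kappa + l - 1}{\kappa + l + 1} \cdot \frac{l+2}{l} \leq 3 \ .
$$
Thus $D_1 \leq 3D_3 \leq 3(D - D_1)$, that is, $D_1 \leq 3D/4$. The lemma now
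follows from (\ref{wirtinger}).
\qed

\begin{lemma}\label{average:p}
We have $\E\, p^2 \leq (2.6)^2 D/n$.
\end{lemma}

\proof
By invariance, $\E\, p^2 = \E\, F^2$, where
$F(x,y) := \mu'(0) = \ip{\varphi_0(0)}{\tau y}$. Let
$\Pi := I - x \otimes x - y \otimes y$ be the projection to $E^{\perp}$. Then
$$
F(x,y) = \ip{\Phi}{\Pi \, Ty} \ , \qquad
\Phi := \frac12\int_{-\pi/2}^{\pi/2} T(\cos u \, x + \sin u \, y) \, du \ .
$$
Fix $y$, and regard these as functions of $x$ on the unit sphere of $y^{\perp}$.
Since $T$ is odd, the substitution $u \mapsto -u$ shows that $\Phi$, and hence
$F$, is odd in $x$. We have $|\Phi| \leq \pi/2$, and $\Phi$ is $1$-Lipschitz
because $\frac12\int_{-\pi/2}^{\pi/2}\cos u \, du = 1$. The derivative of $\Pi$
in a unit direction $z$ orthogonal to $x$ and $y$ is
$-(z \otimes x + x \otimes z)$, which has operator norm one. Consequently,
$$
|\nabla_x F| \leq \left(1 + \frac{\pi}{2}\right)|Ty|
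$$
almost everywhere. The first positive eigenvalue of the Laplacian on $S^{n-2}$
is $n-2$. Applying the Poincar\'e inequality in $x$ and then averaging in $y$,
we obtain
$$
\E\, F^2 \leq \frac{(1 + \pi/2)^2}{n-2} \, D \leq \frac{(2.6)^2}{n} \, D \ .
$$
\qed

\medskip
\noindent
{\it Proof of theorem~\ref{main:2}.\ }
If $D = 0$, the norm is Euclidean and the girth is $2\pi$. Assume that $D > 0$.
The three lemmas give
$$
\E(m_1 - m_0) \geq \left(\frac29 - \frac2n\right) D \ , \qquad
\E\, m_1 \leq D \ , \qquad
\E\, \varepsilon^2 \leq (\sqrt2 + 2.6)^2 \, \frac{D}{n} \leq \frac{17D}{n} \ .
$$
We average the inequality of theorem~\ref{one-plane} and apply the
Cauchy--Schwarz inequality to its middle term. The result is
$$
(1 - \lambda^2)_+ \geq
\left(\frac29 - 105\sqrt{\frac{17}{n}} - \frac{95627}{n}\right) D \ .
$$
For $n \geq 10^7$, the two terms being subtracted are smaller than $0.14$ and
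$0.01$. Hence $(1 - \lambda^2)_+ \geq D/20 > 0$, and so
$\lambda^2 \leq 1 - D/20$.
\qed

\section{A characterization of inner product spaces}

It remains to pass from a fixed finite dimension to arbitrary normed spaces.

\medskip
\noindent
{\it Proof of theorem~\ref{main:1}.\ }
In an inner product space, antipodal points of the unit sphere are at inner
distance $\pi$, so the girth is $2\pi$. Suppose that the norm of $X$ does not
come from an inner product. By the theorem of Jordan and von Neumann
\cite{Jordan-vonNeumann}, the parallelogram law fails for some pair of vectors.
Let $Y$ be a subspace of dimension $10^7$ that contains them. By
proposition~\ref{balanced}, we may identify $Y$ with $\R^{10^7}$ in such a way
that its Cayley transform is balanced. The defect $D$ is positive because $Y$ is
not Euclidean, and theorem~\ref{main:2} gives
$$
\girth(X) \leq \girth(Y) \leq 2\pi\sqrt{1 - D/20} < 2\pi \ .
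$$
\qed

\medskip
Since the proof uses only subspaces of one fixed dimension, the characterization
is stable, uniformly in the dimension of $X$.

\begin{corollary}
For every $\epsilon > 0$ there is a $\delta > 0$ with the following property. If
$\dim X \geq 10^7$ and $\girth(X) > 2\pi - \delta$, then
$$
\|a + b\|^2 + \|a - b\|^2 \leq (2 + \epsilon)\left(\|a\|^2 + \|b\|^2\right)
\quad \mbox{for all } a, b \in X \ .
$$
\end{corollary}

\proof
By proposition~\ref{outside}, the girth of a finite-dimensional space is the
infimum of $\length(q)/\min\|q\|$ over the symmetric loops that avoid the origin.
It is therefore continuous on the Banach--Mazur compactum of spaces of dimension
$10^7$. The best constant in the displayed inequality is also continuous. The
spaces for which this constant is at least $2 + \epsilon$ form a compact set
that does not contain the Euclidean space. By theorem~\ref{main:1}, the girth is
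at most $2\pi - \delta$ on this set, for some $\delta > 0$. If the inequality
fails for $a, b \in X$, then any subspace of dimension $10^7$ through $a$ and $b$
belongs to this set, and hence $\girth(X) \leq 2\pi - \delta$.
\qed

\begin{thebibliography}{99}

\bibitem{Abbondandolo-Benedetti}
A. Abbondandolo and G. Benedetti, {\it On the local systolic optimality of Zoll
contact forms,} Geom. Funct. Anal. {\bf 33} (2023), 299--363.

\bibitem{Alvarez:dual}
J.C. \'Alvarez Paiva, {\it Dual mixed volumes and isosystolic inequalities,}
arXiv preprint, August 2004.

\bibitem{Alvarez:girth}
J.C. \'Alvarez Paiva, {\it Dual spheres have the same girth,} Amer. J. Math.
{\bf 128} (2006), 361--371; arXiv:math/0408414.

\bibitem{Alvarez-Balacheff}
J.C. \'Alvarez Paiva and F. Balacheff, {\it Contact geometry and isosystolic
inequalities,} Geom. Funct. Anal. {\bf 24} (2014), 648--669.

\bibitem{Bernig}
A. Bernig, {\it The isoperimetrix in the dual Brunn--Minkowski theory,} Adv.
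Math. {\bf 254} (2014), 1--14; arXiv:1304.0904.

\bibitem{Faifman}
D. Faifman, {\it The quotient girth of normed spaces, and an extension of
Sch\"affer's dual girth conjecture to Grassmannians,} arXiv:1111.5100.

\bibitem{Golab}
S. Go\l\k{a}b, {\it Quelques probl\`emes m\'etriques de la g\'eom\'etrie de
Minkowski,} Travaux de l'Acad\'emie des Mines \`a Cracovie {\bf 6} (1932).

\bibitem{Jordan-vonNeumann}
P. Jordan and J. von Neumann, {\it On inner products in linear, metric spaces,}
Ann. of Math. {\bf 36} (1935), 719--723.

\bibitem{Lutwak}
E. Lutwak, {\it Dual mixed volumes,} Pacific J. Math. {\bf 58} (1975), 531--538.

\bibitem{Minty}
G.J. Minty, {\it Monotone (nonlinear) operators in Hilbert space,} Duke Math. J.
{\bf 29} (1962), 341--346.

\bibitem{Moreau}
J.-J. Moreau, {\it Proximit\'e et dualit\'e dans un espace hilbertien,} Bull.
Soc. Math. France {\bf 93} (1965), 273--299.

\bibitem{Pu}
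P.M. Pu, {\it Some inequalities in certain nonorientable Riemannian manifolds,}
Pacific J. Math. {\bf 2} (1952), 55--71.

\bibitem{Schaffer:1}
J.J. Sch\"affer, {\it Inner diameter, perimeter, and girth of spheres,} Math.
Ann. {\bf 173} (1967), 59--79.

\bibitem{Schaffer:2}
J.J. Sch\"affer, {\it Geometry of Spheres in Normed Spaces,} Lecture Notes in
Pure and Applied Mathematics 20, Marcel Dekker, New York, 1976.

\end{thebibliography}

\end{document}
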